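\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}{\operatorname*{avg}}

\title{Invariant measures for Kawasaki dynamics in every dimension}
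\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a lattice gas on $\Z^d$ with a finite-range interaction at high temperature, evolving by reversible exchanges with general local rates. We prove that every invariant measure is a mixture of Gibbs measures, so each density carries exactly one extremal invariant measure. Neither the measure nor the rates need be spatially homogeneous. For general rates, this was previously known in dimensions one and two.
\end{abstract}

\section{Introduction}

We study Kawasaki dynamics, the Markov process on $\{0,1\}^{\Z^d}$ with generator
\begin{equation}\label{eq:gen}
\mathcal{L}G(\eta)=\sum_b q_b(\eta)\,[G(\eta^b)-G(\eta)].
\end{equation}
The sum is over nearest-neighbor bonds, and $\eta^b$ is $\eta$ with the values at the ends of $b$ exchanged. The rates $q_b$ are local, bounded above and below, and in detailed balance with a finite-range Hamiltonian $H$ at high temperature. Assumptions~\ref{as:H} and~\ref{as:q} below make this precise. Particles are conserved, and there is an invariant Gibbs measure at each density. The question is whether there are any other steady states.

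The symmetric simple exclusion process is the special case $H=0$, $q_b\equiv1$. Its invariant measures were classified by Liggett and Spitzer using duality; see \cite[Chapter VIII]{Lig}. General rates admit no duality and do not preserve the order of configurations. Holley \cite{Hol} and Georgii \cite{Geo79} used free energy to show that \emph{translation-invariant} steady states are canonical Gibbs measures. The homogeneity assumption was removed in dimensions one and two, by Holley and Stroock \cite{HS} for spin flips and by Vanheuverzwijn \cite{Van} for exchanges. See \cite{Spo} for background and \cite{JK} for more recent entropy methods.

These methods bound the entropy dissipated in a box of radius $R$ by the flux through its boundary. The resulting bound has order $R^{d-2}$, which gives no conclusion when $d\ge3$. For spin flips, the high-temperature case is settled by exponential ergodicity, but the conservation law rules that out here. To our knowledge, the classification for \eqref{eq:gen} has remained open for $d\geq3$, even when $H=0$. We settle it at high temperature. Note that the analogous statement is false for driven exchange dynamics \cite{BL}.

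Our proof bears some resemblance to the uniqueness argument of Drivas, Dunlap, Graham, La, and Ryzhik \cite[Section 5]{DDGLR} for stochastic conservation laws with a nonlinear diffusivity. They follow a dissipated distance between two stationary solutions. Stationarity removes its time derivative and homogeneity removes its flux, so the dissipation vanishes. The solutions are then ordered, and each mean carries at most one extremal invariant measure. The diffusivity need not be known explicitly. Our dissipated quantity is relative entropy, and we have neither homogeneity nor a comparison principle. We recover the comparison structure at large scales, by showing that the density solves a scalar conservation law with a bounded, measurable, elliptic diffusivity. The De Giorgi--Nash theorem then takes the place of homogeneity and forces the dissipation to vanish.

The main difficulty is that the macroscopic density is random, and that its variation must be resolved down to a negative power of $R$. We therefore condition the process on a record of block averages, taken over the past and the future. This costs entropy $O(R^{7/4})$. A non-Gibbs steady state dissipates at least a multiple of $R^2$ in time $R^2$, so the cost is negligible.

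Several ingredients have a history. We use the entropy methods of \cite{GPV,Yau}, in the local form introduced by Fritz \cite{Fri}, and a moving particle lemma in the manner of \cite{SY,Qua}. The passage from a limit equation to a decay estimate is the compactness method of Avellaneda and Lin \cite{AL}. Homogenization methods were brought to particle systems in \cite{GGM}. We do not use the hydrodynamic limit of \cite{VY}, and never identify the diffusivity.

Our result does not reach low temperatures, where the question remains open. To state it, fix a translation-invariant finite-range potential $(\Phi_X)$. At high temperature there is, for each $\rho\in[0,1]$, a unique Gibbs measure $\nu_\rho$ with constant chemical potential and density $\rho$.

\begin{thm}\label{thm:main}
Let $d\ge1$. There is $\beta_0>0$, depending only on $d$ and $\Phi$, such that the following holds for $H=\beta\sum_X\Phi_X$ with $|\beta|\le\beta_0$ and for all rates satisfying Assumption~\ref{as:q}. A probability measure is invariant for \eqref{eq:gen} if and only if it is a mixture of the measures $\nu_\rho$, $\rho\in[0,1]$.
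\end{thm}

\begin{rem}
This is Corollary~\ref{cor:class} combined with Remark~\ref{rem:high}. It rests on Theorem~\ref{thm:decay}, a quantitative estimate valid for every initial law.
\end{rem}

Section~\ref{sec:setting} gives the hypotheses and the full statements. Section~\ref{sec:cond} develops entropy estimates for conditioned dynamics, and Section~\ref{sec:le} proves local equilibrium. In Section~\ref{sec:macro} we derive the macroscopic equation, and in Section~\ref{sec:class} we classify the invariant measures.

\section{Setting and main results}\label{sec:setting}

\subsection{Notation}

We write $|x|$ for the maximum norm, and $B(x,r)$ for the box of lattice points within distance $r$ of $x\in\R^d$. Bonds are oriented as $b=(x,x+e_i)$. We set $\nabla_{xy}G(\eta)=G(\eta^{xy})-G(\eta)$, where $\eta^{xy}$ has the values at $x$ and $y$ exchanged. An integer $r_0\ge1$ bounds all interaction ranges, and $S^+$ is the $r_0$-neighborhood of $S\subset\Z^d$. For a law $\pi$, we write $\pi_\Lambda$ for its marginal on $\Lambda$, $\pi[G]$ for expectation, and $\pi[G\mid S]$ for conditional expectation given $(\eta_y)_{y\in S}$. The constants $C,c>0$, and those implicit in $\asymp$, depend only on $d$, $r_0$, $H$, and the constant $q_0$ below.

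Densities near $0$ and $1$ require an adapted distance. For $p,p'\in[0,1]$, let $\chi(p)=p(1-p)$, $\Theta(p)=\arcsin\sqrt p$, and
\[
\sfs(p,p')=\frac{(p-p')^2}{\chi(p')+|p-p'|},\qquad
\sh(p,p')=\sfs(p,p')\log^2\Big(2+\frac{\sfs(p,p')}{\chi(p')}\Big),
\]
with $0/0=0$. Both $\sfs(p,p')$ and $|\Theta(p)-\Theta(p')|^2$ are comparable to the squared Hellinger distance between the two Bernoulli laws. So, up to constants, $\sfs$ is symmetric and obeys the triangle inequality. It is at most $1$ and convex in $p$. It changes by a bounded factor when an increasing bi-Lipschitz bijection of $[0,1]$ is applied to both arguments. Also,
\begin{equation}\label{eq:s}
|p-p'|\le\sqrt{\chi(p')\sfs(p,p')}+\sfs(p,p'),\qquad \sh(p,p')\le C\frac{(p-p')^2}{\chi(p')}.
\end{equation}
Let $\xi$ be the likelihood ratio of Bernoulli$(p)$ to Bernoulli$(p')$. Since $\xi\log\xi-\xi+1+\xi\log_+^2\xi$ is at most $C(\sqrt\xi-1)^2\log^2(2+(\sqrt\xi-1)^2)$, we have
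\begin{equation}\label{eq:KL}
\mathbb{E}_p[\log\xi+\log_+^2\xi]\le C\sh(p,p').
\end{equation}
Finally, if $R\geq 2$ and $\chi(p')\asymp\chi(\rho')\ge R^{-2d}$, then
\begin{equation}\label{eq:tri}
\sfs(p,p')\le C\big(\sfs(\rho,\rho')+T\big)\quad\Longrightarrow\quad \sh(p,p')\le C\big(\sh(\rho,\rho')+T\log^2R\big).
\end{equation}
To see this, consider which of $\sfs(\rho,\rho')$ and $T$ is larger.

\subsection{Assumptions}

Let $U_x(\eta)$ be the change in $H$ when the value at $x$ goes from $0$ to $1$. For $u\in[0,1]$, set
\[
\gamma_x(u,\eta)=\frac{ue^{-U_x(\eta)}}{1-u+ue^{-U_x(\eta)}}.
\]
Given a field $u\colon\Z^d\to[0,1]$, a Gibbs measure $\nu^u$ is a law under which $\eta_x=1$ with conditional probability $\gamma_x(u(x),\eta)$, given the other sites.

\begin{assumption}[The Hamiltonian]\label{as:H}
The function $H$ is the formal sum of a translation-invariant potential of range at most $r_0$, and the following hold.
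\begin{enumerate}
\item[(i)] We have $\sum_y\sup|\gamma_0(u,\eta)-\gamma_0(u,\eta')|<1$, where the supremum is over $u\in[0,1]$ and over $\eta,\eta'$ that differ only at $y$.
\item[(ii)] For constant $u$, the density $\varrho(u)=\nu^u[\eta_0]$ is a $C^1$ diffeomorphism of $[0,1]$.
\end{enumerate}
\end{assumption}

Part (i) is Dobrushin's condition, and it makes $\nu^u$ unique for every field $u$.

\begin{assumption}[The rates]\label{as:q}
Each $q_b$ depends only on the sites in $b^+$. There is $q_0>0$ such that $q_0\le q_b\le q_0^{-1}$ for all $b$, and $q_b(\eta^b)=q_b(\eta)e^{\nabla_bH(\eta)}$.
\end{assumption}

\begin{rem}\label{rem:high}
Assumption~\ref{as:H} holds for $H=\beta\sum_X\Phi_X$ with $|\beta|$ small. Part (i) is immediate. For (ii), let $P(u)$ be the pressure relative to the Bernoulli$(u)$ product measure. By the convergent polymer expansion \cite{KP}, $P$ is analytic and $O(\beta)$ on a fixed complex neighborhood of $[0,1]$. Hence $\varrho(u)=u+\chi(u)P'(u)$ has derivative $1+O(\beta)$.
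\end{rem}

\subsection{Gibbs measures and dissipation}

For a density profile $\psi\colon\Z^d\to[0,1]$, let $\nu_\psi=\nu^u$ with $u=\varrho^{-1}\circ\psi$. The chemical potential at density $\rho$ is $\lambda(\rho)=\log(u/(1-u))$, where $u=\varrho^{-1}(\rho)$. By Assumption~\ref{as:H}(ii), $\chi\lambda'$ extends to a positive continuous function on $[0,1]$.

We use Dobrushin's comparison theorem \cite[Theorem 8.20]{Geo88} in the following form. Let $W$ be finite, let $\nu$ be the Gibbs distribution on $W$ with field $u$ and some boundary condition, and let $\pi$ be any law on $\{0,1\}^W$. Then, for $x\in W$,
\begin{equation}\label{eq:dob}
|\pi[\eta_x]-\nu[\eta_x]|\le C\sum_{y\in W}e^{-c|x-y|}\,\pi\Big[\big|\pi[\eta_y\mid W\setminus\{y\}]-\gamma_y(u(y),\eta)\big|\Big].
\end{equation}
In particular, changing the boundary condition outside $B(x,\ell)$ changes $\nu[\eta_x]$ by at most $Ce^{-c\ell}$.

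For finite $\Lambda\supset\{x,y\}^+$, define
\[
\sd_{xy}(\pi,\Lambda)=\sum_{\eta\in\{0,1\}^\Lambda}\Big(\sqrt{\pi_\Lambda(\eta)}-\sqrt{\pi_\Lambda(\eta^{xy})e^{\nabla_{xy}H(\eta)}}\Big)^2,
\qquad D_\Lambda(\pi)=\sum_{b\,:\,b^+\subset\Lambda}\sd_b(\pi,\Lambda).
\]
We call $D_\Lambda$ the \emph{dissipation} in $\Lambda$. The function $(\sqrt s-\sqrt{s'})^2$ is convex and subadditive in $(s,s')$. Hence $\sd_{xy}$ and $D_\Lambda$ are convex in $\pi$ and increasing in $\Lambda$. Also $\sd_{xy}\le C$.

\subsection{Main results}

Assumptions~\ref{as:H} and~\ref{as:q} are in force from now on. Our first result says that dissipation dies out locally, uniformly in the initial law.

\begin{thm}\label{thm:decay}
There are $C<\infty$ and $\alpha>0$ with the following property. Let $\mu_t$ be the law of the process at time $t$, started from any law. For all $x\in\Z^d$ and $1\le r\le\sqrt T$,
\[
\frac1{r^2}\int_{T-r^2}^{T+r^2}D_{B(x,r)}(\mu_t)\,dt\le C\Big[r^{d-2}\Big(\frac r{\sqrt T}\Big)^\alpha+r^{-1/4}\Big].
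\]
\end{thm}

When $r$ is a small power of $T$, the right side decays as a power of $T$. For an invariant measure we can send $T\to\infty$ first, which gives the classification.

\begin{cor}\label{cor:class}
The invariant measures of \eqref{eq:gen} are exactly the mixtures of $\nu_\rho$, $\rho\in[0,1]$. In particular, all of them are reversible and translation-invariant.
\end{cor}

\section{Entropy estimates for conditioned dynamics}\label{sec:cond}

Throughout Sections~\ref{sec:cond}--\ref{sec:macro}, $\P$ is the law of the process $\eta(t)$ on a time interval containing $[-R^2,R^2]$, with any initial law. We fix an event $A$ of positive probability, and let $\pi_t$ be the law of $\eta(t)$ under $\P(\,\cdot\mid A)$. For $r\le R$, set
\[
K=\log\frac1{\P(A)},\qquad \sm(t,x)=\pi_t[\eta_x],\qquad
\cE(r)=r^{-d}\int_{-r^2}^{r^2}D_{B(0,r)}(\pi_t)\,dt.
\]

\subsection{Long exchanges}

We begin with the moving particle lemma. The induction on the number of field values follows an idea in \cite{Qua}.

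\begin{lem}\label{lem:move}
If $B(x,|v|)^+\subset\Lambda$ for all $x\in S$, then $\sum_{x\in S}\sd_{x,x+v}(\pi,\Lambda)\le C|v|^2D_\Lambda(\pi)$.
\end{lem}

\begin{proof}
Let $H_\Lambda$ be the sum of the interactions inside $\Lambda$, and put $f=\pi_\Lambda e^{H_\Lambda}$. Then $\sd_{xy}=\sum_\eta e^{-H_\Lambda}(\nabla_{xy}\sqrt f)^2$. An exchange changes the weight $e^{-H_\Lambda}$ by a bounded factor, and $(xy)=(xz)(zy)(xz)$. Thus
\begin{equation}\label{eq:dtri}
\sd_{xy}\le C(\sd_{xz}+\sd_{zy}).
\end{equation}
Fix a shortest lattice path from $0$ to $v$ and translate it to $x$. It suffices to bound $\sd_{x,x+v}$ by $C|v|$ times the sum of $\sd_b$ along this path. By \eqref{eq:dtri}, we may take $|v|$ large.

Choose sites $z_0=x,\dots,z_n=x+v$ along the path, at mutual distances greater than $r_0$ and with consecutive distances at most $C$. Freeze the configuration off these sites, and let $\sd(i,j)$ be the corresponding part of the sum $\sd_{z_iz_j}$. The weight is now proportional to $\prod_i\exp(-U_{z_i}\eta_{z_i})$, where the $U_{z_i}$ are constants from a fixed finite set. We claim that if $U_{z_i},\dots,U_{z_j}$ take at most $k$ values, then
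\[
\sd(i,j)\le C_k(j-i)\sum_{i\le l<j}\sd(l,l+1).
\]
Let $i=i_0<\dots<i_p\le j$ be the indices at which the value $U_{z_i}$ occurs. The remaining indices in $[i,j]$ carry at most $k-1$ values. By induction on $k$ and \eqref{eq:dtri}, which also holds for the frozen sums, the claim holds for the pairs $(i_l,i_{l+1})$ and $(i_p,j)$. Exchanges among the sites $z_{i_l}$ preserve the weight, so
$\sd(i_0,i_p)^{1/2}\le2\sum_l\sd(i_l,i_{l+1})^{1/2}$.
Cauchy--Schwarz and \eqref{eq:dtri} now give the claim. To finish, sum over the frozen configurations and apply \eqref{eq:dtri} to each $\sd_{z_lz_{l+1}}$.
\end{proof}

\subsection{The cost of conditioning}

Conditioning changes the rates, but the total change is controlled by $K$. Let $\iota(w)=w\log w-w+1$. We will use Young's inequality in the form
\begin{equation}\label{eq:young}
wy\le\Gamma\iota(w)+\Gamma(e^{y/\Gamma}-1)\qquad\text{for }w\ge0,\ y\in\R,\ \Gamma>0.
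\end{equation}

\begin{lem}\label{lem:tilt}
There are functions $w_b(t,\eta)\ge0$ such that, for every local $G$, the map $t\mapsto\pi_t[G]$ is absolutely continuous and
\begin{equation}\label{eq:evol}
\frac d{dt}\pi_t[G]=\sum_b\pi_t[q_bw_b\nabla_bG].
\end{equation}
The quantities $K_b(t)=\pi_t[q_b\iota(w_b)]$ satisfy $\sum_b\int K_b\,dt\le K$. If $|\nabla_bG|\le\Gamma$ and $\Lambda$ contains $b^+$ and the support of $G$, then
\begin{equation}\label{eq:speed}
|\pi_t[q_bw_b\nabla_bG]|\le C\Gamma\big(K_b+\sd_b(\pi_t,\Lambda)\big)+C\Gamma^{-1}\pi_t[(\nabla_bG)^2].
\end{equation}
\end{lem}

\begin{proof}
Let $n_b(dt,d\eta)$ be the expected number, given $A$, of exchanges across $b$ at time $t$ from configuration $\eta$. Take finitely many bounded measurable functions $G_b(t,\eta)$. The exponential of
\[
\sum_{\text{exchanges}}G_b(t,\eta(t-))-\int\sum_bq_b(e^{G_b}-1)\,dt
\]
has $\P$-mean at most one. So Jensen's inequality, applied under $\P(\,\cdot\mid A)$, gives
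\[
\sum_b\int G_b\,dn_b-\sum_b\int\pi_t[q_b(e^{G_b}-1)]\,dt\le K.
\]
Taking the supremum over the $G_b$ shows that $n_b=w_bq_b\,\pi_t(d\eta)\,dt$ with $\sum_b\int K_b\le K$. This implies \eqref{eq:evol}.

If $|y|\le\Gamma$, then \eqref{eq:young} gives $|(w-1)y|\le\Gamma\iota(w)+y^2/\Gamma$. It remains to estimate $\pi_t[q_b\nabla_bG]$. Put $\tilde\pi_\Lambda(\eta)=\pi_{t,\Lambda}(\eta^b)e^{\nabla_bH(\eta)}$. By detailed balance,
\[
\pi_t[q_b\nabla_bG]=\frac12\sum_\eta q_b\,(\pi_{t,\Lambda}-\tilde\pi_\Lambda)\nabla_bG .
\]
Cauchy--Schwarz bounds this by $C(\sd_b\,\pi_t[(\nabla_bG)^2])^{1/2}$, and \eqref{eq:speed} follows.
\end{proof}

For $b=(x,y)$, define the mean current $I_b=\pi_t[q_bw_b(\eta_x-\eta_y)]$, and let $\chi_b=\pi_t(\eta_x\ne\eta_y)$ and $e_b=K_b+\sd_b(\pi_t,b^+)$. The probabilities of $(\eta_x,\eta_y)=(1,0)$ and $(0,1)$ are comparable up to an error $Ce_b$. They are at most $\sm(t,x)$ and $1-\sm(t,x)$, respectively. Using this, and optimizing \eqref{eq:speed} over $\Gamma\ge1$, we get for either endpoint $x$ of $b$
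\begin{equation}\label{eq:cur}
\chi_b\le C\big(\chi(\sm(t,x))+e_b\big),\qquad |I_b|\le C\big(\sqrt{\chi(\sm(t,x))\,e_b}+e_b\big).
\end{equation}

\subsection{The dissipation inequality}

Fix a profile $\psi\colon\Z^d\to(0,1)$. For $b=(x,y)$, put $\lambda_b=\lambda(\psi(y))-\lambda(\psi(x))$. Let $\Lambda_n=B(x_0,n)$ and fix an integer $L$. For $x\in\Lambda_{3L}$, define
\begin{equation}\label{eq:hdef}
h(t,x)=\max_S\,\pi_t\Big[\sh\big(\pi_t[\eta_x\mid S],\,\nu_\psi[\eta_x\mid S]\big)\Big].
\end{equation}
The maximum is over the sets $S\subset\Lambda_{3L}\setminus\{x\}$ that lie in one of the half-spaces $\{y:\pm(y_i-x_i)\le2r_0+1\}$. Let $\phi_b$ be the fraction of $n\in\{L,\dots,2L-1\}$ for which $b^+\subset\Lambda_n$.

\begin{prop}\label{prop:ent}
Suppose $|\lambda_b|\le1$ for all $b$, and $L\ge C\log(1/\inf\chi(\psi))$ with $C$ large. For $t_1<t_2$, put
\[
\mathsf D=\int_{t_1}^{t_2}D_{\Lambda_{3L}}(\pi_t)\,dt,\qquad
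\mathsf Y=\mathsf D+\int_{t_1}^{t_2}\Big(\sum_{x\in\Lambda_{3L}}h(t,x)+\sum_{b\subset\Lambda_{3L}}\lambda_b^2\chi_b\Big)dt.
\]
Then
\[
\int_{t_1}^{t_2}\Big(cD_{\Lambda_L}(\pi_t)+\sum_b\phi_b\lambda_bI_b\Big)dt
\le C\Big(\sum_{x\in\Lambda_{3L}}h(t_1,x)+K+\frac{\sqrt{\mathsf D\mathsf Y}}L+\frac{\mathsf Y}{L^2}\Big).
\]
\end{prop}

\begin{proof}
We may assume that all marginals of $\pi_t$ are bounded below. Indeed, $(1-\eps)\pi_t+\eps\nu_{1/2}$ satisfies \eqref{eq:evol} with no larger $K_b$, by convexity, and we can let $\eps\to0$ at the end.

Fix $\Lambda=\Lambda_n$ with $L\le n<2L$, and let $g=\pi_{t,\Lambda}/\nu_{\psi,\Lambda}$. The relative entropy $\pi_t[\log g]$ is nonnegative. The chain rule in lexicographic order and \eqref{eq:KL} bound it by $C\sum_{x\in\Lambda}h(t,x)$. Its derivative is $\sum_b\pi_t[q_bw_b\nabla_b\log g]$. We estimate each term, dropping $t$ from the notation.

\emph{Interior bonds.} Suppose $b=(x,x')$ and $b^+\subset\Lambda$. With $f=\pi_\Lambda e^{H_\Lambda}$, the Gibbs property gives $\n_b\log g=\nabla_b\log f-\lambda_b(\eta_x-\eta_{x'})$, where $\n_b=\nabla_b$. By \eqref{eq:young} with $\Gamma=2$ and detailed balance,
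\[
\pi[q_bw_b\nabla_b\log f]\le2K_b-\sum_\eta e^{-H_\Lambda}q_b(\nabla_b\sqrt f)^2 .
\]
So $b$ contributes at most $2K_b-c\,\sd_b(\pi,\Lambda)-\lambda_bI_b$.

\emph{Boundary bonds.} Suppose $b$ meets $\Lambda$ but $b^+\not\subset\Lambda$. Put $V=\Lambda\cup b^+$ and
\[
F=\frac{\pi_V}{\nu_{\psi,V}},\qquad \sd_b=\sd_b(\pi,V),\qquad y=\nabla_b\log g,\qquad \varphi(y)=L(e^{y/L}-1).
\]
By \eqref{eq:young}, $b$ contributes at most $LK_b+\pi[q_b\varphi(y)]$. Group each $\eta$ with $\eta^b$, labeled so that $y(\eta)\ge0$. With $\tilde\pi_V$ as in Lemma~\ref{lem:tilt}, the pair contributes $q_b(\eta)$ times
\[
\pi_V\varphi(y)+\tilde\pi_V\varphi(-y)\le(\pi_V-\tilde\pi_V)_+\varphi(y)+\pi_V\big(\varphi(y)+\varphi(-y)\big).
\]
Since $\varphi(y)+\varphi(-y)\le\varphi(y)^2/L$, we obtain
\begin{equation}\label{eq:flux}
\pi[q_b\varphi(y)]\le C\sqrt{\sd_bY_b}+CY_b/L,\qquad\text{where } Y_b=\pi[\varphi(y)_+^2].
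\end{equation}

Write $y=y_1+y_2$, with $y_1=\log(g(\eta^b)/F(\eta))$ and $y_2=\log(F(\eta)/g(\eta))$. The ratio $F/g$ is a conditional likelihood ratio on a bounded number of sites, so the hypothesis on $L$ gives $y_2\le L$. Hence $\varphi(y)_+\le C(e^{y_1/2}-1)_++C(y_2)_+$. Using $\nu_{\psi,V}(\eta^b)\asymp\nu_{\psi,V}(\eta)$, we find
\[
Y_b\le C\nu_\psi[(\nabla_b\sqrt F)^2]+C\nu_\psi[(\sqrt F-\sqrt g)^2]+C\pi[(y_2)_+^2].
\]
The first term is at most $C(\sd_b+\lambda_b^2\chi_b)$. The second is at most $C\pi[y_2]$, because relative entropy dominates squared Hellinger distance. Now reveal the sites of $b^+\setminus\Lambda$ one at a time. This writes $y_2$ as a bounded sum of single-site log-likelihood ratios, with conditioning sets allowed in \eqref{eq:hdef}. By \eqref{eq:KL},
\[
Y_b\le C\Big(\sd_b+\lambda_b^2\chi_b+\sum_{x\in b^+}h(t,x)\Big).
\]

Finally, integrate in time and average over $n$. Each bond is a boundary bond for at most $C$ values of $n$, so the boundary terms gain a factor $C/L$. Applying Cauchy--Schwarz to \eqref{eq:flux} completes the proof.
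\end{proof}

A first consequence is the classical bound of order $R^{d-2}$ per unit time.

\begin{cor}\label{cor:apriori}
For all $R\ge1$, we have $\cE(R)\le C(1+R^{-d}K)$.
\end{cor}

\begin{proof}
Since $\cE(R)\le CR^2$, we may assume $R$ is large. Put $\mathsf D_L=\int_{-R^2}^{R^2}D_{B(0,L)}(\pi_t)\,dt$ and take $\psi\equiv1/2$. Then $h\le C$, and $\mathsf Y\le CL^dR^2$. For integers $L\ge R$, Proposition~\ref{prop:ent} yields
\[
\mathsf D_L\le C\big(L^d+K+\sqrt{\mathsf D_{3L}L^d}\big)\le3^{-d-1}\mathsf D_{3L}+C(L^d+K).
\]
Iterate from $L=\lceil R\rceil$, using $\mathsf D_L\le CL^dR^2$ to discard the last term.
\end{proof}

\section{Local equilibrium}\label{sec:le}

We now choose $A$ so that the conditioned process has a deterministic local density. We then show that $\pi_t$ is close to a Gibbs measure at that density, with an error controlled by the dissipation. In the proofs of this section, $R$ is large.

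\subsection{The record}

Let $\ell=\lceil R^{1-1/(8d)}\rceil$. For $z\in\ell\Z^d$, put $\kappa_z(y)=e^{-(|y-z|-\ell)_+}\mathbf 1_{|y-z|\le2\ell}$ and
\[
N_z=\sum_y\kappa_z(y)\eta_y,\qquad M_z=\sum_y\kappa_z(y)(1-\eta_y)e^{-U_y}.
\]
Let $t_j=-R^2+jR^{1/2}$ for $0\le j<2R^{3/2}$. The \emph{record at scale $R$} lists the integer parts of $N_z(\eta(t_j))$ and $M_z(\eta(t_j))$, for all $j$ and all $z\in\ell\Z^d\cap B(0,R)$. It has at most $CR^{3/2+1/8}$ entries, so
\begin{equation}\label{eq:count}
\text{the record takes at most }\exp(CR^{7/4})\text{ values.}
\end{equation}

From now on, assume that the record is constant on $A$. For $t\in[t_j,t_{j+1})$, let $N_z^*$ and $M_z^*$ be the entries at time $t_j$. Then $N_z^*+M_z^*\asymp\ell^d$. Define
\[
u_z(t)=\frac{N_z^*}{N_z^*+M_z^*},\qquad
\sigma_z(t)=1+\pi_t\Big[\big(\sqrt{N_z}-\sqrt{N_z^*}\big)^2+\big(\sqrt{M_z}-\sqrt{M_z^*}\big)^2\Big],
\]
and $\sigma(t)=\sum_{|z|\le7R/8}\sigma_z(t)$. The next lemma says that the record remains accurate between the times $t_j$.

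\begin{lem}\label{lem:conc}
We have $\int_{-R^2}^{R^2}\sigma(t)\,dt\le CR^{17/8}+CR\big(R^d\cE(R)+K\big)$.
\end{lem}

\begin{proof}
A bond can change $N_z$ only if it holds a particle. Also $\kappa_z(y')\le C\kappa_z(y)+Ce^{-\ell}$ when $|y-y'|\le r_0+1$. Hence $|\nabla_bN_z|\le C$ and $\sum_b(\nabla_bN_z)^2\le C(N_z+1)$. Arguing with holes, the same bounds hold for $M_z$.

On $[t_j,t_{j+1})$, consider $G=(N_z-N_z^*)^2/(N_z+N_z^*+1)$. The preceding bounds give $|\nabla_bG|\le C$ and $\sum_b(\nabla_bG)^2\le C(G+1)$. By \eqref{eq:speed} with $\Gamma=R^{1/2}$,
\[
\frac d{dt}\pi_t[G]\le CR^{-1/2}(\pi_t[G]+1)+CR^{1/2}\sum_{b\subset B(z,3\ell)}\big(K_b+\sd_b(\pi_t,B(0,R))\big).
\]
At time $t_j$ we have $G\le1$. Apply Gr\"onwall's inequality, and use $(\sqrt{N_z}-\sqrt{N_z^*})^2\le G+1$. The argument for $M_z$ is identical. Now integrate in time and sum over the $O(R^{1/8})$ boxes $B(z,3\ell)$, which have bounded overlap.
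\end{proof}

\subsection{Conditional probabilities}

Suppose $|x|\le3R/4$ and $\Lambda\supset B(x,13\ell)$. With $c$ as in \eqref{eq:dob}, define
\[
\eps_\Lambda(t,x)=\ell^{-d}\sum_{y\in B(x,\ell)}e^{-c|x-y|}\sum_{|v|\le11\ell}\sd_{y,y+v}(\pi_t,\Lambda)+\ell^{-d}\sum_{|z-x|\le8\ell}\sigma_z(t).
\]
Summing over all such $x$, Lemma~\ref{lem:move} gives
\begin{equation}\label{eq:epssum}
\sum_x\eps_\Lambda(t,x)\le C\big(\ell^2D_\Lambda(\pi_t)+\sigma(t)\big).
\end{equation}
We fix $t$ and suppress it in the next statement and its proof.

\begin{prop}\label{prop:le}
The following hold at all sites where $\eps_\Lambda$ is defined.
\begin{enumerate}
\item[(a)] If $|x-x'|\le2\ell$, then $\sfs(\sm(x),\sm(x'))\le C(\eps_\Lambda(x)+\eps_\Lambda(x'))$.
\item[(b)] Let $\psi$ be a profile with $\chi(\psi(x))\ge R^{-2d}$. Suppose that $\chi(\psi(y))\le2\chi(\psi(x))$ and $\sfs(\psi(y),\psi(x))\le\vartheta|x-y|^2$ for $y\in B(x,\ell)$. If $S\subset\Lambda\setminus\{x\}$ lies in a half-space as in \eqref{eq:hdef}, then
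\[
\pi\Big[\sh\big(\pi[\eta_x\mid S],\nu_\psi[\eta_x\mid S]\big)\Big]\le C\sh(\sm(x),\psi(x))+C\big(\eps_\Lambda(x)+\vartheta\big)\log^2R.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Put $V=S\cup B(x,\ell)^+$ and $W=B(x,\ell)\setminus S$. The half-space condition lets us choose $z\in\ell\Z^d$ with $|z-x|\le8\ell$ and $B(z,2\ell)\cap V=\emptyset$.

\emph{Step 1: one site.} Fix $y\in W$. Write $\langle G\rangle=\pi[G\mid V\setminus\{y\}]$ and $p_y=\langle\eta_y\rangle$. Let $y'\in B(z,2\ell)$. On $\{\eta_y=1,\eta_{y'}=0\}$ we have $\nabla_{yy'}H=U_{y'}-U_y$, and the exchange leaves $V\setminus\{y\}$ untouched. Subadditivity of $(\sqrt s-\sqrt{s'})^2$ therefore gives
\[
\pi\Big[\Big(\langle\eta_y(1-\eta_{y'})e^{-U_{y'}}\rangle^{1/2}-\langle(1-\eta_y)e^{-U_y}\eta_{y'}\rangle^{1/2}\Big)^2\Big]\le C\sd_{yy'}(\pi,\Lambda).
\]
Sum over $y'$ with weights $\kappa_z(y')$, using subadditivity again. Then replace $M_z,N_z$ by $M_z^*,N_z^*$, at a cost $C\sigma_z$. We obtain
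\[
\pi\Big[\Big(\sqrt{p_yM_z^*}-\sqrt{(1-p_y)e^{-U_y}N_z^*}\Big)^2\Big]\le C\sum_{|v|\le11\ell}\sd_{y,y+v}(\pi,\Lambda)+C\sigma_z.
\]
The square on the left equals $(M_z^*+e^{-U_y}N_z^*)\sin^2\big(\Theta(p_y)-\Theta(\gamma_y(u_z,\eta))\big)$. Hence
\begin{equation}\label{eq:onesite}
\sum_{y\in W}e^{-c|x-y|}\,\pi\big[\sfs(p_y,\gamma_y(u_z,\eta))\big]\le C\eps_\Lambda(x).
\end{equation}

\emph{Step 2: comparison.} Let $u$ be a field with $\chi(u(y))\le C\chi(u(x))$ on $W$. Apply \eqref{eq:dob} to $\pi$ conditioned on $V\setminus W$, and then average given $S$. By \eqref{eq:s} and Cauchy--Schwarz,
\[
\big|\pi[\eta_x\mid S]-\nu^u[\eta_x\mid S]\big|\le C\big(\sqrt{\chi(u(x))\,T}+T\big),
\]
where
\[
T=e^{-c\ell}+\sum_{y\in W}e^{-c|x-y|}\Big(\pi\big[\sfs(p_y,\gamma_y(u_z,\eta))\mid S\big]+\sfs(u_z,u(y))\Big).
\]
The term $e^{-c\ell}$ accounts for the boundary condition outside $B(x,\ell)$. Since $\nu^u[\eta_x\mid S]$ is an average of $\gamma_x(u(x),\cdot)$, we have $\chi(\nu^u[\eta_x\mid S])\asymp\chi(u(x))$. Therefore
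\begin{equation}\label{eq:compare}
\sfs\big(\pi[\eta_x\mid S],\nu^u[\eta_x\mid S]\big)\le CT.
\end{equation}

\emph{Step 3: conclusion.} Take $S=\emptyset$ and $u\equiv u_z$. Then \eqref{eq:onesite} and \eqref{eq:compare} give
\[
\sfs(\sm(x),\varrho(u_z))\le C\eps_\Lambda(x).
\]
If $|x-x'|\le2\ell$, the same $z$ can be used for both points, which proves (a). For (b), take $u=\varrho^{-1}\circ\psi$. By the last display,
\[
\sfs(u_z,u(y))\le C\big(\sfs(\sm(x),\psi(x))+\eps_\Lambda(x)+\vartheta|x-y|^2\big).
\]
So $T\le C\sfs(\sm(x),\psi(x))+T'$, where $T'\geq0$ and $\pi[T']\le C(\eps_\Lambda(x)+\vartheta)$. Now (b) follows from \eqref{eq:compare} and \eqref{eq:tri}.
\end{proof}

\section{The macroscopic conservation law}\label{sec:macro}

The goal of this section is the following one-step decay estimate.

\begin{prop}\label{prop:step}
There are $\theta\in(0,1)$ and $C<\infty$ such that, if $R\ge1$ and the record at scale $R$ is constant on $A$, then
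\[
\cE(\theta R)\le\tfrac12\cE(R)+CR^{-d}(K+R).
\]
\end{prop}

We argue by contradiction. We rescale the mean density and current, and extract a limit. We then show that the limit solves a uniformly parabolic equation, and use its H\"older continuity to improve the bound on the dissipation.

The value of $\theta$ is chosen at the end, in terms of the constants $C$ and $c$ alone. Suppose the estimate fails with constant $n$, for each $n$, and some $R_n$, $\P_n$, $A_n$. We mostly suppress $n$ and write $\cE=\cE(R)$. Since $\cE(\theta R)\le\theta^{-d}\cE$ and $\cE\le CR^2$, we have $R\to\infty$ and
\begin{equation}\label{eq:regime}
K+R=o(R^d\cE),\qquad \cE\le C,\qquad \int_{-R^2}^{R^2}\sigma\,dt=o(\ell^2R^d\cE).
\end{equation}
The last two bounds come from Corollary~\ref{cor:apriori} and Lemma~\ref{lem:conc}. The symbols $o$ and $O$ may depend on the cylinders and test functions under consideration, but $C$ and $c$ do not.

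\subsection{Rescaled fields}

For $\zeta=(\tau,\xi)\in\R\times\R^d$, let $Q_r(\zeta)=(\tau-r^2,\tau+r^2)\times(\xi+(-r,r)^d)$, and $Q_r=Q_r(0)$. Define
\[
\cD(Q_r(\zeta))=R^{-d}\int_{R^2(\tau-r^2)}^{R^2(\tau+r^2)}D_{B(R\xi,Rr)}(\pi_t)\,dt .
\]
Then $\cD(Q_1)=\cE$ and $\cD(Q_\theta)=\theta^d\cE(\theta R)$.

Extend $\sm(t,\cdot)$ to be constant on the unit cube centered at each site. On the cube of $x$, let the $i$th component of a vector field $I$ interpolate linearly between $I_{(x-e_i,x)}$ and $I_{(x,x+e_i)}$. Then $\partial_t\sm+\nabla\cdot I=0$. By \eqref{eq:cur}, we can write $I=I^0+I^1$ with $|I^0|^2\le C\chi(\sm)e$ and $|I^1|\le Ce$, where $e=\sum_{b\ni x}e_b$ on the cube of $x$.

Let $\cK$ be a probability kernel supported in $[-\ell/2,\ell/2]^d$, obtained by rescaling the square of a fixed smooth function. On $Q_{1/2}$, define
\[
(m,J,J')(\tau,\xi)=\big(\cK*\sm,\ R\,\cK*I^0,\ R\,\cK*I^1\big)(R^2\tau,R\xi).
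\]

\begin{lem}\label{lem:fields}
We have $\partial_\tau m+\nabla\cdot(J+J')=0$ and $\int_{Q_{1/2}}|J'|\le C\cE/R$. For each fixed $Q_r(\zeta)\subset Q_{1/2}$,
\begin{equation}\label{eq:energy}
\int_{Q_r(\zeta)}\frac{|\nabla m|^2+|J|^2}{\chi(m)}\le C\cD(Q_{2r}(\zeta))+o(\cE).
\end{equation}
Moreover, $\int_{Q_{1/2}}\sfs\big(\sm(R^2\tau,R\xi),m(\tau,\xi)\big)\,d\tau\,d\xi\le C(\ell/R)^2\cE$.
\end{lem}

\begin{proof}
The claims about $J$ and $J'$ follow from Cauchy--Schwarz, the concavity of $\chi$, and $\sum_b\int K_b\le K=o(R^d\cE)$.

Fix a point in the unscaled variables, and let $\bar m$ be the value of $\cK*\sm$ there. Let $\bar\eps$ be the average of $\eps_\Lambda$ over the sites within distance $\ell$ of that point. By Proposition~\ref{prop:le}(a) and the convexity of $\sfs$, each of these sites satisfies $\sfs(\sm(x),\bar m)\le C(\eps_\Lambda(x)+\bar\eps)$. With \eqref{eq:epssum} and \eqref{eq:regime}, this gives the last claim.

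Next, $\cK*|\sm-\bar m|\le2\chi(\bar m)$, as for any variable with values in $[0,1]$. Hence Cauchy--Schwarz and the definition of $\sfs$ yield
\[
|\nabla\cK*(\sm-\bar m)|^2\le3\chi(\bar m)\,\frac{|\nabla\cK|^2}{\cK}*\sfs(\sm,\bar m)\le C\chi(\bar m)\,\ell^{-2}\bar\eps .
\]
Take $\Lambda=B(R\xi,2Rr)$, where $\zeta=(\tau,\xi)$, and apply \eqref{eq:epssum} and \eqref{eq:regime} to get \eqref{eq:energy}.
\end{proof}

\subsection{Compactness}

The function $\sh$ grows slightly faster than $\sfs$, so we need some extra integrability. We write $\av$ for an average.

\begin{lem}\label{lem:sob}
There is $\epsilon=\epsilon(d)>0$ such that the following holds. Let $f\colon Q_{2r}\to[0,1]$ satisfy $\partial_\tau f+\nabla\cdot F=0$. Suppose that, for some $\rho\in(0,1)$ and $\Xi>0$,
\[
\av_{Q_{2r}}\big(|f-\rho|+r|F|\big)\le\sqrt{\Xi\,\chi(\rho)},\qquad r^2\av_{Q_{2r}}|\nabla\Theta(f)|^2\le\Xi.
\]
Then $\av_{Q_r}\sfs(f,\rho)^{1+\epsilon}\le C\,\Xi^{1+\epsilon}$.
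\end{lem}

\begin{proof}
By scaling, take $r=1$. Put $W=(\Theta(f)-\Theta(\rho))/\sqrt\Xi$ and $G(\tau)=1+\|\nabla W(\tau)\|_{L^2((-2,2)^d)}$. Let $f_s$ be a spatial mollification of $f$ at scale $s\le1$. The equation controls the variation of $f_s$ in time, so $|f_s-\rho|\le Cs^{-d-1}\sqrt{\Xi\chi(\rho)}$ on $Q_1$. By the convexity of $\sfs$, the integral of $\sfs(f_s,f)$ over $(-1,1)^d$ is at most $Cs^2\Xi G^2$. Therefore, on this cube,
\[
\|W(\tau)\|_{L^2}\le C(sG+s^{-d-1})\le CG^{(d+1)/(d+2)},
\]
where we took $s=G^{-1/(d+2)}$. By the Gagliardo--Nirenberg inequality, $\|W(\tau)\|_{L^p}^p\le CG^2$ for $p>2$ close enough to $2$. Integrate in $\tau$.
\end{proof}

We use a normalization that covers all amplitudes and densities at once. Set
\[
\bar\chi=\cE+\int_{Q_{1/2}}\chi(m),\qquad a=\sqrt{\cE\bar\chi},\qquad \rho=\av_{Q_{1/2}}m,
\]
\[
v_n=\frac{m-\rho}a,\qquad j_n=\frac Ja,\qquad \omega_n(s)=\frac{\chi(\rho+as)}{\bar\chi}.
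\]
Note that $\cE\le a\le\bar\chi\le C$, and that $J'/a\to0$ in $L^1$. By \eqref{eq:energy} and Cauchy--Schwarz, $\int_{Q_{1/2}}(|\nabla v_n|+|j_n|)\le C$.

We recall the parabolic Poincar\'e inequality: if $\partial_\tau f+\nabla\cdot F=0$ on $Q_r$, then
\begin{equation}\label{eq:poin}
\int_{Q_r}\big|f-\av_{Q_r}f\big|\le Cr\int_{Q_r}(|\nabla f|+|F|).
\end{equation}
It follows from the spatial Poincar\'e inequality, since the equation controls the time variation of a smoothly weighted mean. Thus $\int_{Q_{1/2}}|v_n|\le C$. A spatial mollification of $v_n$ at scale $s$ is within $Cs$ of $v_n$ in $L^1_{\rm loc}$, and has bounded variation in spacetime, uniformly in $n$. So, along a subsequence, $v_n\to v$ in $L^1(Q_{1/4})$.

Since $\chi(\rho)\le\av(\chi(m)+|m-\rho|)\le C\bar\chi$, the concave polynomials $\omega_n$ have coefficients bounded by $C$. Along a further subsequence, $\omega_n\to\omega$, and $\rho$ and $a$ converge. Then $\bar\chi\lambda'(\rho+as)$ converges locally uniformly on $\{\omega>0\}$, to a continuous function $\varkappa(s)\asymp1/\omega(s)$.

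Move $\rho$ toward $1/2$ by the distance $\min(a,|\rho-1/2|)$, and call the result $\rho^*$. Since $\bar\chi\le C(\chi(\rho)+a)$ and $\bar\chi\le C$, we have $\chi(\rho^*)\ge c\bar\chi$. In the limit, this gives a point
\begin{equation}\label{eq:star}
s^*\in[-1,1]\quad\text{with}\quad\omega(s^*)\ge c.
\end{equation}
Lemma~\ref{lem:sob} with $\Xi=C\cE$ shows that
\begin{equation}\label{eq:ui}
\sfs(m,\rho^*)/\cE\ \text{ is bounded in }L^{1+\epsilon}(Q_{1/4}).
\end{equation}
By \eqref{eq:s}, $v_n$ and $\omega_n(v_n)\le C(1+|v_n|)$ are bounded in the same space. So $\omega_n(v_n)\to\omega(v)\geq 0$ in $L^1$. By \eqref{eq:energy} and H\"older's inequality, $\nabla v_n$ and $j_n$ are bounded in some $L^{1+\epsilon'}(Q_{1/4})$. We may assume that they converge weakly, to $\nabla v$ and $j$.

Set $\Delta(Q)=\limsup_n\cD(Q)/\cE$. By lower semicontinuity, for $Q_r(\zeta)\subset Q_{1/4}$,
\begin{equation}\label{eq:limit}
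\partial_\tau v+\nabla\cdot j=0,\qquad \int_{Q_r(\zeta)}\frac{|\nabla v|^2+|j|^2}{\omega(v)}\le C\Delta(Q_{2r}(\zeta)).
\end{equation}
Finally, for $b=(x,x+e_i)$, place the mass $\sd_b(\pi_t,B(0,R))\,dt/(R^d\cE)$ at $(t/R^2,x/R)$. This defines probability measures on $\overline{Q_1}$, and we let $\mathfrak e$ be a subsequential limit. Since $\sd_b$ increases with the box, $\Delta(Q)\le\mathfrak e(\overline Q)$.

\subsection{Ellipticity}

Fix $Q_{4r}(\zeta)\subset Q_{1/4}$, and an affine function $l$ of the space variable with $\omega(l)>0$ on the closure of this cylinder. Set
\[
\cH(r)=\limsup_n\frac1{r^2\cE}\int_{Q_{4r}(\zeta)}\sh(m,\rho+al).
\]

\begin{lem}\label{lem:limineq}
There is a weight $\phi$ with $\mathbf 1_{Q_r(\zeta)}\le\phi\le\mathbf 1_{Q_{2r}(\zeta)}$, a rescaled translate of a fixed function, such that
\begin{equation}\label{eq:limineq}
c\,\Delta(Q_r(\zeta))+\int\phi\,\varkappa(l)\,\nabla l\cdot j\le C\cH(r)+C\sqrt{\cH(r)\,\Delta(Q_{4r}(\zeta))}.
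\end{equation}
\end{lem}

\begin{proof}
Write $\zeta=(\tau,\xi)$. Let $\psi(x)=\rho+al(x/R)$ on $B(R\xi,4rR)$, and extend $\psi$ by projecting onto this box. Then $\chi(\psi)=\bar\chi\,\omega_n(l)\ge R^{-d}$ for large $n$, by \eqref{eq:regime}. Also $\lambda_b^2=O(\cE/(R^2\bar\chi))$.

Apply Proposition~\ref{prop:ent} with $x_0=R\xi$, $L=\lceil rR\rceil$, and $t_2=R^2(\tau+r^2)$. Average over $t_1\in R^2[\tau-4r^2,\tau-r^2]$ and divide by $R^d\cE$. The averages over $t_1$ and over the boxes produce the weight $\phi$.

The hypotheses of Proposition~\ref{prop:le}(b) hold with $\vartheta=O(\cE/R^2)$ and $\Lambda=B(0,R)$. We combine it with \eqref{eq:epssum}, \eqref{eq:tri}, and the last claim of Lemma~\ref{lem:fields}. Because $(\ell/R)^2\log^2R\to0$, we get
\[
R^{-d-2}\int\sum_{x\in\Lambda_{3L}}h(t,x)\,dt\le C\int_{Q_{4r}(\zeta)}\sh(m,\rho+al)+o(\cE).
\]
By \eqref{eq:cur}, the other two terms in $\mathsf Y$ are $O(R^d\cE)$. They come with a negative power of $L$, so they disappear in the limit. The term $K$ disappears by \eqref{eq:regime}.

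It remains to identify the current term. The rescaled current has $L^1$ norm $O(a)$. It is integrated against $\phi\lambda'(\psi)a\nabla l$, which has size $O(\cE/a)$ and varies by $o(\cE/a)$ over distances $\ell/R$. So interpolating and mollifying the current, and dropping $J'$, changes this term by $o(\cE)$. After division by $\cE$, it converges to $\int\phi\,\varkappa(l)\nabla l\cdot j$.
\end{proof}

\begin{lem}\label{lem:elliptic}
Almost everywhere in $Q_{1/4}$, we have $|\nabla v|^2+|j|^2\le-C\,\nabla v\cdot j$.
\end{lem}

\begin{proof}
By \eqref{eq:limit}, $\nabla v$ and $j$ vanish almost everywhere on $\{\omega(v)=0\}$. So consider $\zeta=(\tau,\xi)$ with $\omega(v(\zeta))>0$. We may assume that $\zeta$ is a Lebesgue point, for parabolic cylinders, of $v$, $\nabla v$, $j$, and the integrand in \eqref{eq:limit}. We may also assume that $\mathfrak e(\overline{Q_r(\zeta)})\le C_\zeta r^{d+2}$. In this proof, $o(\cdot)$ refers to $r\to0$.

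Let $l(\xi')=v(\zeta)+\nabla v(\zeta)\cdot(\xi'-\xi)$. Apply \eqref{eq:poin} to $v-l$, with flux $j-j(\zeta)$, and sum over dyadic radii to control the means. This gives
\begin{equation}\label{eq:diff}
\av_{Q_r(\zeta)}|v-l|=o(r).
\end{equation}
Now fix a small $r$ and take $n$ large. By \eqref{eq:energy}, \eqref{eq:diff}, and the bound on $\mathfrak e$, Lemma~\ref{lem:sob} applies to $m$ on $Q_{8r}(\zeta)$, with reference density $\rho+av(\zeta)$ and $\Xi=C_\zeta r^2\cE$. Put $X=\sh(m,\rho+al)/(r^2\cE)$. Since $\chi(\rho+al)\ge\cE/C_\zeta$, we conclude that
\[
\limsup_n\av_{Q_{4r}(\zeta)}X^{1+\epsilon/2}\le C_\zeta .
\]
On the other hand, $X^{1/2}\le C_\zeta|v_n-l|/r$ by \eqref{eq:s}. So \eqref{eq:diff} and H\"older's inequality give $\limsup_n\av X=o(1)$. That is, $\cH(r)=o(r^{d+2})$.

The right side of \eqref{eq:limineq} is therefore $o(r^{d+2})$. Bound $\Delta(Q_r(\zeta))$ from below by \eqref{eq:limit} on $Q_{r/2}(\zeta)$, divide by $r^{d+2}$, and let $r\to0$. At $\zeta$, we find
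\[
\frac{|\nabla v|^2+|j|^2}{\omega(v)}\le-C\varkappa(v)\,\nabla v\cdot j .
\]
Since $\varkappa\asymp1/\omega$, the lemma follows.
\end{proof}

\subsection{Regularity of the limit}

By Lemma~\ref{lem:elliptic}, we can write $j=-\mathsf A\nabla v$, where $\mathsf A$ is a measurable matrix field with $|\mathsf A|\le C$ and $p\cdot\mathsf Ap\ge c|p|^2$. Thus $v$ solves the conservation law
\begin{equation}\label{eq:pde}
\partial_\tau v=\nabla\cdot(\mathsf A\nabla v)\quad\text{in }Q_{1/4}.
\end{equation}

\begin{lem}\label{lem:holder}
There is $\alpha_0\in(0,1)$, depending only on the constants in the assumptions, such that $|v|\le C$ on $Q_{1/8}$ and $\operatorname{osc}_{Q_r}v\le Cr^{\alpha_0}$ for $r\le1/8$.
\end{lem}

\begin{proof}
We have $\|v\|_{L^1}\le C$. So the claim is the De Giorgi--Nash theorem \cite[Chapter VI]{Lie}, once we know that $v\in L^2_{\rm loc}H^1_{\rm loc}$. If $\omega$ is bounded above, this follows from \eqref{eq:limit} and \eqref{eq:poin}, together with the spatial Poincar\'e inequality and the local boundedness of mollifications of $v$.

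Otherwise, $\omega$ is affine and nonconstant. After replacing $v$ by $\pm v$ plus a constant, we have $v\ge1$, $v\in L^{1+\epsilon}$, and $\int|\nabla v|^2/v<\infty$. Suppose $v\in L^p_{\rm loc}$ for some $p>1$. Define $\Psi$ by $\Psi(0)=\Psi'(0)=0$ and $\Psi''(s)=\min(s,M)^{p-1}/s$. Then
\[
\partial_\tau\Psi(v)+\nabla\cdot(\Psi'(v)j)=\Psi''(v)\nabla v\cdot j .
\]
To justify this, mollify \eqref{eq:pde} in space. By Cauchy--Schwarz, the mollified right side is dominated by $C_M$ times the mollification of $|\nabla v|^2/v$. The left side converges because $\Psi'$ grows logarithmically, while $v$ and $j$ have better than $L^1$ integrability.

Now $\Psi(s)+\Psi'(s)^2/\Psi''(s)\le C_ps^p$, uniformly in $M$. Test with the square of a cutoff, use Lemma~\ref{lem:elliptic}, and let $M\to\infty$. This shows that $v^{p/2}$ lies locally in $L^\infty L^2\cap L^2H^1$. Hence $v\in L^{p(1+2/d)}_{\rm loc}$. After finitely many steps we can take $p=2$, as required.
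\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
For $r\le1/32$, apply Lemma~\ref{lem:limineq} at $\zeta=0$ with the constant
\[
l=(1-r^{\alpha_0})v(0)+r^{\alpha_0}s^* .
\]
By concavity and \eqref{eq:star}, $\omega(l)\ge cr^{\alpha_0}$. By Lemma~\ref{lem:holder}, $|v-l|\le Cr^{\alpha_0}$ on $Q_{4r}$. The functions $\sh(m,\rho+al)/\cE$ are uniformly integrable by \eqref{eq:ui}. By \eqref{eq:s}, they are at most $C(v_n-l)^2/\omega_n(l)$. Therefore
\[
\cH(r)\le Cr^{-2}\int_{Q_{4r}}\frac{(v-l)^2}{\omega(l)}\le Cr^{d+\alpha_0}.
\]
Put $\delta(r)=r^{-d}\Delta(Q_r)$. Then \eqref{eq:limineq} becomes
\[
\delta(r)\le Cr^{\alpha_0}+C\sqrt{r^{\alpha_0}\delta(4r)}\le\tfrac14\delta(4r)+Cr^{\alpha_0}.
\]
Since $\delta(1/8)\le8^d$, iteration gives $\theta>0$, depending only on the constants, with $\delta(\theta)\le1/4$. But the failure of the proposition for this $\theta$ implies $\delta(\theta)\ge1/2$. This is a contradiction.
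\end{proof}

\section{Classification of the invariant measures}\label{sec:class}

We first iterate Proposition~\ref{prop:step}, refining the conditioning as the scale grows.

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
The assumptions are stable under translations, so we move $(T,x)$ to the origin. We must show that, for the unconditioned process,
\begin{equation}\label{eq:goal}
\cE(r)\le C\big[(r/\sqrt T)^\alpha+r^{7/4-d}\big].
\end{equation}
For $d=1$ this follows from Corollary~\ref{cor:apriori}, so let $d\ge2$.

Let $R_k=\theta^{-k}r$ for $0\le k\le k_*$, where $k_*$ is the largest index with $R_{k_*}\le\sqrt T$. Let $\mathcal P_k$ be the partition generated by the records at scales $R_0,\dots,R_k$. Write $\cE_A$ and $K_A$ for the quantities associated with an atom $A$. By \eqref{eq:count},
\[
\sum_{A\in\mathcal P_k}\P(A)K_A\le\log|\mathcal P_k|\le CR_k^{7/4}.
\]
Define $X_k=\sum_{A\in\mathcal P_k}\P(A)\,\cE_A(R_k)$. Dissipation is convex, so refining a partition can only increase its average. Thus $\cE(r)\le X_0$, and Proposition~\ref{prop:step} gives
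\[
X_{k-1}\le\sum_{A\in\mathcal P_k}\P(A)\,\cE_A(R_{k-1})\le\tfrac12X_k+CR_k^{7/4-d}.
\]
By Corollary~\ref{cor:apriori}, $X_{k_*}\le C$. Hence $\cE(r)\le C2^{-k_*}+Cr^{7/4-d}$, which is \eqref{eq:goal} with $\alpha=\log2/\log(1/\theta)$.
\end{proof}

It remains to identify the measures with no dissipation. This is classical \cite{Geo79}, and we include the short argument.

\begin{proof}[Proof of Corollary~\ref{cor:class}]
Each $\nu_\rho$ is reversible by detailed balance, so every mixture is invariant. Conversely, let $\mu$ be invariant. Sending $T\to\infty$ in Theorem~\ref{thm:decay}, we get $D_{B(0,r)}(\mu)\le Cr^{-1/4}$. The left side increases with $r$, so it vanishes for all $r$.

By Lemma~\ref{lem:move}, $\sd_{yy'}(\mu,\Lambda)=0$ for all $y,y'$ and all large $\Lambda$. Let $G$ be a local function that does not depend on $\eta_y$. For $y'$ sufficiently far away,
\[
\mu\big[\eta_y(1-\eta_{y'})e^{-U_{y'}}G\big]=\mu\big[(1-\eta_y)e^{-U_y}\eta_{y'}G\big].
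\]
Choose a sequence $y'\to\infty$ along which $\eta_{y'}$ and $(1-\eta_{y'})e^{-U_{y'}}$ converge weakly in $L^2(\mu)$, to $N$ and $M$. These limits are nonnegative and tail measurable, and $N+M\ge c$. For every $y$ and $G$ as above,
\[
\mu[\eta_yMG]=\mu[(1-\eta_y)e^{-U_y}NG].
\]
Therefore $\mu[\eta_y\mid\Z^d\setminus\{y\}]=\gamma_y(u,\eta)$, where $u=N/(N+M)$ is tail measurable. Conditionally on $u$, the measure $\mu$ is thus a Gibbs measure with constant field $u$. By Dobrushin uniqueness, it equals $\nu_{\varrho(u)}$. Averaging over $u$ completes the proof.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AL} M. Avellaneda and F.-H. Lin, Compactness methods in the theory of homogenization, \emph{Comm. Pure Appl. Math.} 40 (1987).
\bibitem{BL} M. Bramson and T. M. Liggett, Exclusion processes in higher dimensions: stationary measures and convergence, \emph{Ann. Probab.} 33 (2005), 2255--2313.
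\bibitem{DDGLR} T. D. Drivas, A. Dunlap, C. Graham, J. La, and L. Ryzhik, Invariant measures for stochastic conservation laws on the line, arXiv preprint (January 2022).
\bibitem{Fri} J. Fritz, On the diffusive nature of entropy flow in infinite systems, \emph{Comm. Math. Phys.} 133 (1990).
\bibitem{Geo79} H.-O. Georgii, \emph{Canonical Gibbs Measures}, Lecture Notes in Math. 760, Springer, 1979.
\bibitem{Geo88} H.-O. Georgii, \emph{Gibbs Measures and Phase Transitions}, de Gruyter, 1988.
\bibitem{GGM} A. Giunti, C. Gu, and J.-C. Mourrat, Quantitative homogenization of interacting particle systems, \emph{Ann. Probab.} 50 (2022).
\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou, and S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, \emph{Comm. Math. Phys.} 118 (1988).
\bibitem{Hol} R. Holley, Pressure and Helmholtz free energy in a dynamic model of a lattice gas, \emph{Proc. Sixth Berkeley Symp. Math. Statist. Probab.}, vol. III, 1972.
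\bibitem{HS} R. Holley and D. Stroock, In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state, \emph{Comm. Math. Phys.} 55 (1977).
\bibitem{JK} B. Jahnel and C. K\"ulske, Attractor properties for irreversible and reversible interacting particle systems, arXiv:1507.01244.
\bibitem{KP} R. Koteck\'y and D. Preiss, Cluster expansion for abstract polymer models, \emph{Comm. Math. Phys.} 103 (1986).
\bibitem{Lie} G. M. Lieberman, \emph{Second Order Parabolic Differential Equations}, World Scientific, 1996.
\bibitem{Lig} T. M. Liggett, \emph{Interacting Particle Systems}, Springer, 1985.
\bibitem{Qua} J. Quastel, Bulk diffusion in a system with site disorder, \emph{Ann. Probab.} 34 (2006).
\bibitem{Spo} H. Spohn, \emph{Large Scale Dynamics of Interacting Particles}, Springer, 1991.
\bibitem{SY} H. Spohn and H.-T. Yau, Bulk diffusivity of lattice gases close to criticality, \emph{J. Stat. Phys.} 79 (1995).
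\bibitem{Van} P. Vanheuverzwijn, A note on the stochastic lattice gas model, \emph{J. Phys. A} 14 (1981).
\bibitem{VY} S. R. S. Varadhan and H.-T. Yau, Diffusive limit of lattice gas with mixing conditions, \emph{Asian J. Math.} 1 (1997).
\bibitem{Yau} H.-T. Yau, Relative entropy and hydrodynamics of Ginzburg--Landau models, \emph{Lett. Math. Phys.} 22 (1991).
\end{thebibliography}

\end{document}
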